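\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lat}{\mathbb{L}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tn}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1\vert\kern-0.25ex\vert\kern-0.25ex\vert}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\epsilon}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
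\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}

\title[Central Limit Theorems at Almost Every Temperature]{Central Limit Theorems for Lattice Models\\ at Almost Every Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a reflection positive random field on $\Z^d$, ergodic in one coordinate direction, satisfies the Central Limit Theorem as soon as its susceptibility is finite. No mixing rate, monotonicity or finitary coding is required. For lattice models we obtain convergence to a Brownian sheet wherever the pressure has a finite second derivative. Consequently, for every symmetric nearest-neighbour interaction and in every dimension, the energy has Gaussian fluctuations at Lebesgue almost every temperature, in each reflection positive pure phase. The results apply to the hard-core, Potts and $O(n)$ models, to weighted colourings, and to lattice gauge theories.
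\end{abstract}

\maketitle

\section{Introduction}

The Central Limit Theorem (CLT) is expected to govern every system in thermal equilibrium that is not at a phase transition. As long as the specific heat is finite, the energy of a large region should have Gaussian fluctuations, of the order of the square root of the volume. The specific heat is the second derivative of a convex function, so it is finite at almost every temperature. The CLT should therefore hold at almost every temperature, whatever the phase diagram looks like.

Known proofs of the CLT for Gibbs measures need much more information. They rely on mixing estimates~\cite{Bol82,Ded98,Kun82}, on the location of the zeros of the partition function~\cite{IS79}, or on a special form of the observable~\cite{CJ98}. The result closest to the above picture is Newman's theorem~\cite{New80,New83}, which asks only for a finite susceptibility, but is confined to systems with the FKG property.

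Recently Brice\~no, Kosloff and Paviato~\cite{BKP26} proved the CLT, convergence to a Brownian sheet, and rates of convergence for finitary factors of iid processes whose coding radius has enough moments; see~\cite{CGT26} for concentration in the same setting. Through a theorem of Spinka~\cite{Spi20}, their results cover the hard-core model, proper colourings and other spaces of graph homomorphisms in the regime of strong spatial mixing. This route cannot cover a whole phase diagram, because coexistence of phases obstructs finitary coding~\cite{vdBS99}. Even where the Gibbs measure is unique, no good coding is known for most models at intermediate temperatures.

In this work we replace mixing by a symmetry that all these nearest-neighbour models have at every value of their parameters, namely reflection positivity. We prove:
\begin{itemize}
\item The CLT for local observables of a reflection positive field with summable covariances, see Theorem~\ref{thm:CLT}. For observables such as the energy, either the variance grows faster than the volume or the CLT holds, see Theorem~\ref{thm:dichotomy}.
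\item Convergence to a Brownian sheet under a hypothesis on the pressure alone, in every reflection positive pure phase, see Theorem~\ref{thm:FCLT}.
\item The CLT and its functional version at almost every temperature, for every symmetric nearest-neighbour model, see Corollary~\ref{cor:ae}.
\end{itemize}
The phases in question always exist. They include the pure phases selected by periodic boundary conditions, and the Gibbs measure itself whenever it is unique. To our knowledge, the last result is new even for the hard-core model and for the classical Heisenberg model.

Our strategy is to cut a sum into parallel slabs and to follow its characteristic function from one slab to the next in the Hilbert space of the transfer operator. The total norm lost along the way is at most one, and this controls the first-order effect of the dependence by two-point functions (Proposition~\ref{prop:key}). The second-order terms are handled by induction on the dimension. The duality behind the first step is the one used by Kipnis and Varadhan~\cite{KV86} for reversible Markov chains. Induction on the dimension is familiar from mixing fields and martingale fields~\cite{Bra92,Vol15}. Reflection positivity was used to study block spins by Hegerfeldt and Nappi~\cite{HN77}, who related mixing to a spectral gap of the transfer operator. Here no gap is assumed. The link with the pressure is the chessboard estimate of Fr\"ohlich, Israel, Lieb and Simon~\cite{FILS78}, in an infinite-volume form modelled on one of Hadas and Peled~\cite{HP22}.

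Unlike~\cite{BKP26}, we treat only local observables and obtain no rates. Section~\ref{sec:results} contains the definitions, the statements and the applications, and Section~\ref{sec:proofs} contains the proofs.

\section{Results}\label{sec:results}

Let $A$ be a compact metric space, for instance a finite alphabet. Spins sit on the lattice $\Lat=\kappa^{-1}\Z^d$, where $\kappa$ is a fixed positive integer. The main case is $\kappa=1$, while $\kappa=2$ makes room for variables on edges. The shifts act on $A^\Lat$ by $(T^ix)_z=x_{z+i}$ for $i\in\Z^d$. A function is \emph{local} if it depends on finitely many spins. An isometry $\gamma$ of $\Lat$ acts on functions by $(\gamma F)(x)=F(x\circ\gamma)$, so if $F$ depends on the spins in a set $E$, then $\gamma F$ depends on those in $\gamma(E)$.

\subsection{Setup}

\subsubsection{Reflection Positivity}

For $1\le k\le d$ and $m\in\Z$, let $\theta_{k,m}$ be the reflection in the hyperplane $\{z_k=m\}$.

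\begin{defin}
A probability measure $\mu$ on $A^\Lat$ is \emph{reflection positive} if, for all $k$ and $m$, it is invariant under $\theta_{k,m}$ and
\[
\E_\mu[F\cdot\theta_{k,m}F]\ge0
\]
for every real $F\in L^2(\mu)$ that depends only on the spins in $\{z_k\ge m\}$.
\end{defin}

Such a measure is invariant under the shifts by $2\Z^d$. We call it \emph{ergodic} if it is ergodic for this group.

The group generated by the $\theta_{k,m}$ acts simply transitively on the unit cubes $Q_i=i+[0,1]^d$, $i\in\Z^d$. A \emph{cube function} is a real function $f$ of the spins in $Q_0$. We write $f_i=\gamma_if$, where $\gamma_i$ is the element of the group that maps $Q_0$ to $Q_i$. If $f$ is invariant under the $d$ coordinate reflections of the cube $Q_0$, then simply $f_i=f\circ T^i$.

\subsubsection{Lattice Models and Their Phases}

Fix a probability measure on $A$ with full support, and denote by $\lambda$ its product over any set of sites. A \emph{model} is a continuous cube function $\omega\ge0$, not identically zero. We assume that $A$ is finite or that $\omega>0$. The formal weight of a configuration is $\prod_i\omega_i$, and the zeros of $\omega$ are hard constraints.

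Every symmetric nearest-neighbour interaction is of this form. Indeed, for $\kappa=1$ and a continuous symmetric $\phi\colon A\times A\to\R$, the Hamiltonian $\sum_{z\sim z'}\phi(x_z,x_{z'})$ equals $\sum_if_i$, with
\begin{equation}\label{eq:energy}
f(x)=2^{1-d}\sum_{\text{edges }zz'\text{ of }Q_0}\phi(x_z,x_{z'}).
\end{equation}
Single-site terms are shared among $2^d$ cubes in the same way. For finite $\Gamma\subset\Z^d$, the sum $\sum_{i\in\Gamma}f_i$ is the energy of the region $\bigcup_{i\in\Gamma}Q_i$, where a term on the boundary is counted with the fraction of its adjacent cubes that lie in the region.

On the torus $\Lat/2N\Z^d$, which has $(2N)^d$ unit cubes, define
\[
\cZ_N(\omega)=\int\prod_i\omega_i\,d\lambda,\qquad d\mu_N=\cZ_N(\omega)^{-1}\prod_i\omega_i\,d\lambda .
\]
We regard $\mu_N$ as a measure on periodic configurations in $A^\Lat$. The \emph{pressure} is
\begin{equation}\label{eq:pressure}
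p(\omega)=\lim_{N\to\infty}(2N)^{-d}\log\cZ_N(\omega).
\end{equation}
Let $H_E(\mu)$ be the relative entropy, with respect to $\lambda$, of the marginal of $\mu$ on $E\cap\Lat$. The specific entropy of a $2\Z^d$-invariant measure is $s(\mu)=-\lim_NN^{-d}H_{[0,N]^d}(\mu)$.

\begin{defin}\label{def:phase}
A \emph{phase} of the model $\omega$ is an ergodic reflection positive measure $\mu$ which is an equilibrium measure, that is, $s(\mu)+\E_\mu[\log\omega]=p(\omega)$.
\end{defin}

The next proposition collects standard facts. We recall the proof in Subsection~\ref{subsec:pressure}.

\begin{prop}\label{prop:phases}
For every model the limit~\eqref{eq:pressure} exists and is finite. If $\mu$ is a weak limit point of $\{\mu_N\}_{N\ge1}$, then almost every ergodic component of $\mu$ is a phase.
\end{prop}

Equilibrium measures are Gibbs measures, see~\cite[Chapter~4]{Rue04} and~\cite[Chapter~15]{Geo11}. Hence a unique Gibbs measure is a phase. Its tail is trivial, so it is also ergodic under the single shift $T^{2e_1}$.

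\subsection{Main Results}

A sequence $\{\Gamma_n\}_{n\ge1}$ of non-empty finite subsets of $\Z^d$ is \emph{F\o lner} if $|\Gamma_n\triangle(\Gamma_n+i)|=o(|\Gamma_n|)$ for each $i\in\Z^d$. We write $\longrightarrow_d$ for convergence in distribution, and $\mathcal N(0,0)$ is the point mass at zero.

\begin{thm}[CLT]\label{thm:CLT}
Let $\mu$ be shift-invariant, reflection positive, and ergodic under $T^{2e_1}$. Let $f\in L^2(\mu)$ be real and local with $\E_\mu[f]=0$, and assume that
\begin{equation}\label{eq:summable}
\sum_{i\in\Z^d}\big|\E_\mu[f'\,(f\circ T^i)]\big|<\infty\qquad\text{for each }f'\in\{f,\theta_{1,0}f,\dots,\theta_{d,0}f\}.
\end{equation}
Then, for every F\o lner sequence,
\[
|\Gamma_n|^{-1/2}\sum_{i\in\Gamma_n}f\circ T^i\longrightarrow_d\mathcal N(0,\sigma^2),\qquad\sigma^2=\sum_{i\in\Z^d}\E_\mu[f\,(f\circ T^i)].
\]
\end{thm}

If the mirror images of $f$ are translates of $f$, as for a function of the spin at the origin, then~\eqref{eq:summable} says only that the series for $\sigma^2$ converges absolutely. For cube functions even this can be dropped.

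\begin{thm}[Dichotomy]\label{thm:dichotomy}
Let $\mu$ be reflection positive and ergodic under $T^{2e_1}$. Let $f\in L^2(\mu)$ be a cube function with $\E_\mu[f]=0$, and let $\Gamma_n=\{1,\dots,2n\}^d$. Then the limit
\[
\sigma^2=\lim_{n\to\infty}|\Gamma_n|^{-1}\Var_\mu\Big(\sum_{i\in\Gamma_n}f_i\Big)
\]
exists in $[0,\infty]$. If it is finite, then $|\Gamma_n|^{-1/2}\sum_{i\in\Gamma_n}f_i\longrightarrow_d\mathcal N(0,\sigma^2)$.
\end{thm}

Our next result makes no assumption on correlations. For a model $\omega$ and a continuous cube function $f$, the function $p_f(t)=p(\omega e^{tf})$ is convex. We define the \emph{response} of the model to $f$ by
\begin{equation}\label{eq:response}
\chi(f)=\limsup_{t\to0}\frac{p_f(t)+p_f(-t)-2p_f(0)}{t^2}\in[0,\infty].
\end{equation}
Up to powers of the temperature, this is the specific heat when $f$ is the energy, and the thermodynamic susceptibility when $f$ is the magnetisation. If $\chi(f)<\infty$, then $p_f$ is differentiable at zero. In that case we set, for $t\in[0,1]^d$ and $[0,nt]=\prod_k[0,nt_k]$,
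\[
W_{n,t}(f)=\sum_{i\in\Z^d}\Leb\big([0,nt]\cap Q_i\big)\,\big(f_i-p_f'(0)\big).
\]
Let $W$ be the Brownian sheet, the centred Gaussian process on $[0,1]^d$ with covariance $\prod_k\min(s_k,t_k)$. We write $\longrightarrow_w$ for weak convergence in $\mathcal C([0,1]^d)$.

\begin{thm}[Convergence to Brownian Sheet]\label{thm:FCLT}
Let $\omega$ be a model and let $f$ be a continuous cube function with $\chi(f)<\infty$. In every phase $\mu$ of $\omega$ we have $\E_\mu[f]=p_f'(0)$, and there is $\sigma^2\in[0,\chi(f)]$ such that
\[
|\Gamma_n|^{-1/2}\sum_{i\in\Gamma_n}\big(f_i-p_f'(0)\big)\longrightarrow_d\mathcal N(0,\sigma^2)
\]
for every F\o lner sequence, with convergence of all moments. Moreover,
\[
n^{-d/2}W_n(f)\longrightarrow_w\sigma W .
\]
\end{thm}

\begin{cor}[Almost Every Temperature]\label{cor:ae}
Let $\omega$ be a model, let $f^{(1)},\dots,f^{(r)}$ be continuous cube functions, and set $\omega_\beta=\omega\exp\big(-\sum_j\beta_jf^{(j)}\big)$ for $\beta\in\R^r$. For Lebesgue almost every $\beta$, the conclusions of Theorem~\ref{thm:FCLT} hold in every phase of $\omega_\beta$ and for every linear combination $f$ of $f^{(1)},\dots,f^{(r)}$.
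\end{cor}

\begin{proof}
The function $\beta\mapsto p(\omega_\beta)$ is finite and convex. By Alexandrov's theorem~\cite{Ale39}, it has a second-order Taylor expansion at almost every $\beta$. At such a point the response of $\omega_\beta$ to each linear combination of the $f^{(j)}$ is finite.
\end{proof}

The limit is degenerate only in trivial situations, by a classical conditioning argument (compare~\cite{DT77}).

\begin{prop}\label{prop:positive}
In Theorem~\ref{thm:FCLT}, for every even $M\ge2$,
\[
\sigma^2\ge M^{-d}\,\E_\mu\Big[\Var_\mu\Big(\sum_{i\in\{0,\dots,M-1\}^d}f_i\ \Big|\ x_z,\ z\notin(0,M)^d\Big)\Big].
\]
In particular, if $\omega>0$, then $\sigma^2>0$ unless no change of a single spin ever changes $\sum_if_i$.
\end{prop}

\begin{remark}
The following examples explain the hypotheses.
\begin{enumerate}[(i)]
\item Reflection positivity cannot be dropped from Theorem~\ref{thm:CLT}. There are strongly mixing orthogonal sequences which fail the CLT~\cite{Her83}.
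\item Ergodicity under $2\Z^d$ is not enough in Theorem~\ref{thm:CLT}. For independent random signs $\xi_i$ and $\eta_j$, the field $\xi_i\eta_j$ on $\Z^2$ is ergodic, orthogonal and reflection positive, and its limit law is a product of two Gaussians (compare~\cite{WW13}). Theorem~\ref{thm:FCLT} needs no ergodicity in a single direction.
\item The null set in Corollary~\ref{cor:ae} can be non-empty. In zero field, the magnetisation of the critical planar Ising model has a non-Gaussian limit~\cite{CGN16}.
\item The reflection symmetry of the model matters. For dimers on the honeycomb lattice, the fluctuation field of the edge densities contains a derivative of the Gaussian free field for an open set of weights~\cite{Bou07}, so it is not white noise.
\end{enumerate}
We do not know whether $\sigma^2=\chi(f)$ for almost every $\beta$, and we make no claim about equilibrium measures that are not reflection positive.
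\end{remark}

\subsection{Applications to Statistical Mechanics}

If a symmetric nearest-neighbour model has a unique Gibbs measure, then Theorems~\ref{thm:CLT} and~\ref{thm:dichotomy} apply to it. So throughout the uniqueness regime the CLT is reduced to a statement about two-point functions. We now list some consequences of Corollary~\ref{cor:ae}. They need no further hypothesis and hold for every $d\ge2$.

\begin{enumerate}
\item \emph{Hard-core model.} For almost every activity, the number of particles satisfies the CLT and converges to a Brownian sheet in every phase. Proposition~\ref{prop:positive} with $M=4$ gives $\sigma^2>0$, since the interior of the box may always be empty or contain one particle at its centre. The even and odd Gibbs measures are phases. Indeed, each is a limit of finite-volume measures symmetric about any prescribed lattice hyperplane, each has trivial tail, and periodic Gibbs measures of this model are equilibrium measures.

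\item \emph{Potts and clock models.} For any number of states, and for ferromagnetic or antiferromagnetic coupling, the energy~\eqref{eq:energy} has non-degenerate Gaussian fluctuations in every phase at almost every temperature. The same holds for an arbitrary symmetric $\phi$ that is not constant.

\item \emph{Graph homomorphisms.} Let $H$ be a finite graph with at least one edge, and give each vertex of $H$ an activity. For almost every vector of activities, the numbers of sites mapped to the vertices of $H$ are jointly asymptotically Gaussian in every phase. This covers weighted proper colourings and the Widom--Rowlinson model with any number of types.

\item \emph{Continuous spins.} Let $A$ be the unit sphere in $\R^n$ and $\phi(a,b)=-a\cdot b$. For every $n$ and almost every temperature, the energy has non-degenerate Gaussian fluctuations in every phase. This includes the low temperatures in $d\ge3$, at which the continuous symmetry is broken.

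\item \emph{Lattice gauge theories.} Let $A$ be a compact group of unitary matrices and $\kappa=2$, and use only the spins at midpoints of edges. Orient each edge away from the endpoint at which its varying coordinate is even. The reflections preserve this orientation, so the Wilson action has the form $\sum_if_i$. It therefore has Gaussian fluctuations in every phase at almost every coupling.
\end{enumerate}

\section{Proofs}\label{sec:proofs}

In Subsections~\ref{subsec:transfer}--\ref{subsec:cov}, $\mu$ is a reflection positive measure and $\E=\E_\mu$. We write $U^yF=F\circ T^{2y}$ for $y\in\Z^d$, and $U_k=U^{e_k}$. Let $\cI_k$ be the $\sigma$-algebra of events that are $U_k$-invariant up to null sets, and let $\cJ_k=\cI_1\cap\dots\cap\cI_k$.

\subsection{The Transfer Operator}\label{subsec:transfer}

Fix a direction $k$ and abbreviate $\theta_m=\theta_{k,m}$ and $U=U_k$. Then
\[
\theta_{m+r}=U^r\theta_m=\theta_mU^{-r}.
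\]
Let $L_m^+$ and $L_m^-$ be the spaces of complex square-integrable functions of the spins in $\{z_k\ge m\}$ and in $\{z_k\le m\}$, respectively. On each of them
\[
\langle F,G\rangle_m=\E\big[F\cdot\theta_m\overline G\big]
\]
is a positive semi-definite Hermitian form. We write $\tn{F}_m=\langle F,F\rangle_m^{1/2}$, or $\tn{F}_{k,m}$ when the direction matters. Note that $\tn{F}_m\le\|F\|_2$ and $\tn{U^sF}_m=\tn{F}_{m-2s}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
|\E[\Psi G]|=|\langle G,\theta_m\overline\Psi\rangle_m|\le\tn{\Psi}_m\tn{G}_m,\qquad\Psi\in L_m^-,\ G\in L_m^+.
\end{equation}
Let $\mathcal H_m$ be the Hilbert space obtained from $(L_m^+,\langle\cdot,\cdot\rangle_m)$ by factoring out null vectors and completing. The following lemma is the usual method of multiple reflections, see~\cite{GJ87}.

\begin{lem}\label{lem:transfer}
Let $r\ge0$, $\Psi\in L_m^-$, and $\psi=\theta_m\overline\Psi\in L_m^+$.
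\begin{enumerate}[(i)]
\item If $F$ depends only on the spins in $\{m\le z_k\le m+r\}$ and $|F|\le1$, then $\tn{\Psi F}_{m+r}\le\tn{\Psi}_m$.
\item The shift $U$ induces a self-adjoint operator $P$ on $\mathcal H_m$ with $0\le P\le1$, and for $G\in L_m^+$,
\[
\tn{G}_{m-r}^2=\langle P^rG,G\rangle_m,\qquad\tn{\Psi}_{m+r}^2=\langle P^r\psi,\psi\rangle_m .
\]
In particular, both quantities are non-increasing in $r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Phi=F\cdot\theta_{m+r}\overline F$, and define $M\colon L_m^+\to L_m^+$ by $MG=\Phi\cdot U^rG$. Clearly $\|MG\|_2\le\|G\|_2$. Since $\theta_{m+r}\Phi=\overline\Phi$, applying $\theta_{m+r}$ inside the expectation gives
\[
\langle MG,G'\rangle_m=\E\big[\overline\Phi\cdot\theta_mG\cdot U^r\overline{G'}\big]=\langle G,MG'\rangle_m .
\]
Hence $\tn{MG}_m^2\le\tn{G}_m\tn{M^2G}_m$. Iterating,
\[
\tn{MG}_m\le\tn{G}_m^{1-2^{-j}}\tn{M^{2^j}G}_m^{2^{-j}}\le\tn{G}_m^{1-2^{-j}}\|G\|_2^{2^{-j}},
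\]
and letting $j\to\infty$ we get $\tn{MG}_m\le\tn{G}_m$. Part (i) follows because $\tn{\Psi F}_{m+r}^2=\langle M\psi,\psi\rangle_m$ and $\tn{\psi}_m=\tn{\Psi}_m$.

Taking $F=1$ and $r=1$ shows that $U$ induces a self-adjoint contraction $P$. The two identities in (ii) follow from $\theta_{m\pm r}=U^{\pm r}\theta_m$, and the first of them with $r=1$ shows that $P\ge0$.
\end{proof}

Invariant functions behave like constants in this calculus.

\begin{lem}\label{lem:invariant}
Let $Z\in L^2(\mu)$ be real, with $U^LZ=Z$ for some $L\ge1$. Then $Z\in L_m^+\cap L_m^-$ and $\theta_mZ=Z$ for every $m$. In particular, $UZ=Z$. If moreover $|Z|\le1$, then $\tn{ZG}_m\le\tn{G}_m$ for $G\in L_m^+$.
\end{lem}

\begin{proof}
Approximate $Z$ in $L^2$ by a local function and shift the latter by a large positive or negative power of $U^L$. This shows that $Z\in L_m^\pm$. The function $Z'=Z-\theta_mZ$ is also $U^L$-invariant, so it lies in $L_m^+$. As $\theta_mZ'=-Z'$, reflection positivity gives $-\|Z'\|_2^2\ge0$, and so $Z'=0$. Finally, $\tn{G}_m^2-\tn{ZG}_m^2=\tn{(1-Z^2)^{1/2}G}_m^2\ge0$.
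\end{proof}

The next inequality plays the role that Newman's inequality for characteristic functions~\cite{New80} plays for FKG systems. It bounds correlations with an arbitrarily long product by covariances between mirror images.

\begin{prop}\label{prop:key}
Let $h\ge1$ and $q_0,\dots,q_N$ be integers with $q_j+h\le q_{j+1}$. For $0\le j<N$, let $F_j$ depend only on the spins in $\{q_j+h\le z_k\le q_{j+1}\}$, with $|F_j|\le1$, and let $G_j\in L_{q_j}^+$. Set $\Psi_0=1$ and $\Psi_j=F_0\cdots F_{j-1}$. Then
\[
\sum_{j=0}^{N-1}\big|\E[\Psi_jG_j]\big|\le\bigg(\sum_{j=0}^{N-1}\sum_{s=0}^\infty\tn{G_j}_{q_j-sh}^2\bigg)^{1/2}.
\]
\end{prop}

\begin{proof}
We may assume that the right-hand side is finite. Fix $j$, work in $\mathcal H_{q_j}$, and let $\psi_j=\theta_{q_j}\overline{\Psi_j}$. By Lemma~\ref{lem:transfer}(ii),
\[
c_j:=\sum_{s\ge0}\tn{G_j}_{q_j-sh}^2=\sum_{s\ge0}\langle P^{sh}G_j,G_j\rangle_{q_j}.
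\]
By the spectral theorem, $G_j$ is the image under $(1-P^h)^{1/2}$ of a vector of squared norm $c_j$. Therefore
\[
\big|\E[\Psi_jG_j]\big|^2=|\langle G_j,\psi_j\rangle_{q_j}|^2\le c_j\,\langle(1-P^h)\psi_j,\psi_j\rangle_{q_j}.
\]
Both parts of Lemma~\ref{lem:transfer} now give
\[
\langle(1-P^h)\psi_j,\psi_j\rangle_{q_j}=\tn{\Psi_j}_{q_j}^2-\tn{\Psi_j}_{q_j+h}^2\le\tn{\Psi_j}_{q_j}^2-\tn{\Psi_{j+1}}_{q_{j+1}}^2 .
\]
The sum of these differences over $j$ is at most $1$. The Cauchy--Schwarz inequality in $j$ completes the proof.
\end{proof}

\subsection{A General Central Limit Theorem}\label{subsec:general}

For $0\le k\le d$ we identify $\Z^k$ with $\Z^k\times\{0\}^{d-k}$. A \emph{weight} on $\Z^k$ is a finitely supported function $a\colon\Z^k\to\R$. We write $\|a\|$ for its $\ell^2$ norm, and
\[
S_a(w)=\sum_{y\in\Z^k}a_y\,U^yw,\qquad\partial a=\max_{1\le j\le k}\|a-a(\cdot+e_j)\|,
\]
with $\partial a=0$ if $k=0$. A sequence of weights $\{a^n\}$ is \emph{flat} if $\|a^n\|=1$ and $\partial a^n\to0$.

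Fix a real $v\in L^2(\mu)$ which depends only on the spins in $[-r_0,r_0]^d$. Let $\cE_k$ be the real linear span of the functions $U^yv$ with $y\in\{0\}^k\times\Z^{d-k}$. Thus $\cE_d=\R v$. We consider two conditions on $v$.

\begin{enumerate}
\item[(B)] There is $K$ such that $\E[S_a(v)^2\mid\cI_1]\le K\|a\|^2$ almost surely, for every weight $a$ on $\Z^d$.
\item[(M)] For every $1\le k\le d$ and $w\in\cE_k$,
\[
\tau_w(g):=\sup_{\{b^n\}}\ \limsup_{n\to\infty}\sum_{|m|\ge g}\tn{S_{b^n}(w)}_{k,m}^2\longrightarrow0\qquad\text{as }g\to\infty,
\]
where the supremum is over flat sequences on $\Z^{k-1}$.
\end{enumerate}
In (M), the function $S_{b^n}(w)$ depends only on the spins in $\{|z_k|\le r_0\}$, so the seminorms are defined for $g\ge r_0$. Condition (B) implies that each $w\in\cE_k$ has a constant $K_w$ such that
\begin{equation}\label{eq:Bw}
\E[S_a(w)^2\mid\cI_1]\le K_w\|a\|^2\qquad\text{for every weight $a$ on }\Z^k .
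\end{equation}

\begin{prop}\label{prop:general}
Assume \textup{(B)} and \textup{(M)}, and let $1\le k\le d$ and $w\in\cE_k$. There is a bounded $\cJ_k$-measurable function $\Sigma_k(w)\ge0$ such that
\begin{equation}\label{eq:Pk}
\E\big[Ze^{\ii tS_{a^n}(w)}\big]\to\E\big[Ze^{-t^2\Sigma_k(w)/2}\big]\qquad\text{and}\qquad\E[S_{a^n}(w)^2]\to\E[\Sigma_k(w)]
\end{equation}
for every flat sequence $\{a^n\}$ on $\Z^k$, every $t\in\R$, and every bounded $\cJ_k$-measurable $Z$.
\end{prop}

\begin{proof}
We use induction on $k$. Convergence in distribution together with convergence of second moments gives uniform integrability. So~\eqref{eq:Pk} implies that the variables $S_{a^n}(w)^2$ are uniformly integrable, and that
\begin{equation}\label{eq:weakvar}
\E[Z\,S_{a^n}(w)^2]\to\E[Z\,\Sigma_k(w)]\qquad\text{for bounded $\cJ_k$-measurable }Z.
\end{equation}

Fix $k$ and $w\in\cE_k$, and assume the proposition for $k-1$ if $k\ge2$. All reflections below are in direction $k$, and $U=U_k$. Fix integers $\ell\ge1$ and $g\ge\max(r_0,1)$ with $\tau_w(g)<\infty$. We use blocks of $\ell$ layers separated by gaps of $2g$ layers, and set
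\[
L=\ell+2g,\qquad u_j=L^{-1/2}\sum_{s=jL}^{jL+\ell-1}U^sw\in\cE_{k-1},\qquad\eta=\frac{\ell\,\tau_w(g)}{g}.
\]

\smallskip
\emph{Step 1: a law of large numbers for the squares.} We claim that there are a $\cJ_k$-measurable $V$ with $0\le V\le K_w$, and numbers $\epsilon_R\to0$, with the following property. For every flat sequence $\{b^n\}$ on $\Z^{k-1}$, the variables $S_{b^n}(u_0)^2$ are uniformly integrable, and for all $R\ge1$,
\begin{equation}\label{eq:LLN}
\limsup_{n\to\infty}\bigg\|\frac1R\sum_{j=0}^{R-1}S_{b^n}(u_j)^2-V\bigg\|_1\le\epsilon_R .
\end{equation}

If $k=1$, then $S_{b^n}(u_j)^2=U^{jL}u_0^2$. By Lemma~\ref{lem:invariant}, the invariant $\sigma$-algebra of $U^L$ is $\cI_1$. The claim follows from the ergodic theorem and~\eqref{eq:Bw}, with $V=\E[u_0^2\mid\cI_1]$.

If $k\ge2$, define a random $R\times R$ matrix $C$ by
\[
4C_{jj'}=\Sigma_{k-1}(u_j+u_{j'})-\Sigma_{k-1}(u_j-u_{j'}).
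\]
By~\eqref{eq:weakvar}, for each $c\in\R^R$ we have $\Sigma_{k-1}(\sum_jc_ju_j)=c^TCc$ almost surely, and $C_{jj}=U^{jL}C_{00}$. Now $S_{b^n}(\sum_jc_ju_j)=S_a(w)$ for a weight $a$ on $\Z^k$ with $\|a\|\le\|c\|$. Since $\cJ_{k-1}\subseteq\cI_1$, it follows from~\eqref{eq:Bw} and~\eqref{eq:weakvar} that $0\le c^TCc\le K_w\|c\|^2$. So almost surely all eigenvalues of $C$ lie in $[0,K_w]$. By the ergodic theorem, $R^{-1}\tr C$ converges in $L^1$ as $R\to\infty$ to some $V$ with values in $[0,K_w]$. This limit is $\cJ_{k-1}$-measurable and $U^L$-invariant, hence $\cJ_k$-measurable by Lemma~\ref{lem:invariant}.

By the induction hypothesis, the vector $(S_{b^n}(u_j))_{j<R}$ converges in distribution, jointly with $(C,V)$, to a vector $\xi$ whose conditional law given $(C,V)$ is $\mathcal N(0,C)$. The squares of its coordinates are uniformly integrable. The conditional variance of $\|\xi\|^2$ is $2\tr(C^2)\le2RK_w^2$. Hence the left-hand side of~\eqref{eq:LLN} equals
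\[
\E\big|R^{-1}\|\xi\|^2-V\big|\le K_w\sqrt{2/R}+\|R^{-1}\tr C-V\|_1=:\epsilon_R,
\]
which proves the claim.

\smallskip
\emph{Step 2: blocks.} Let $\{a^n\}$ be flat on $\Z^k$, and fix $R$. In Steps 2--4, $o(1)$ refers to $n\to\infty$ with all other parameters fixed. Write $a^n_s=a^n(\cdot,s)$ for the slice at height $s$, which is a weight on $\Z^{k-1}$. Translating $a^n$ does not affect~\eqref{eq:Pk}, so we may assume that $a^n_s=0$ for $s<0$. By the Cauchy--Schwarz inequality,
\[
\max_s\|a_s^n\|^2\le\sum_s\big|\|a_{s+1}^n\|^2-\|a_s^n\|^2\big|\le2\,\partial a^n .
\]

We modify $a^n$ three times. First, on each interval $[mRL,(m+1)RL)$ we replace all slices by the first one. This changes $a^n$ by at most $(RL)^2\partial a^n$ in norm. Second, we erase the slices $a'$ with $\partial a'>(\partial a^n)^{1/2}\|a'\|$. Since $\sum_s(\partial a^n_s)^2\le k(\partial a^n)^2$, their total squared norm is at most $RLk\,\partial a^n$. Third, we erase the slices at heights in the gaps $[jL+\ell,(j+1)L)$, whose total squared norm is $2g/L+o(1)$. By~\eqref{eq:Bw} we obtain
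\begin{equation}\label{eq:blocks}
\bigg\|S_{a^n}(w)-\sum_{j=0}^{N-1}D_j\bigg\|_2\le\sqrt{2K_wg/L}+o(1),\qquad D_j=\alpha_jS_{b_j}(u_j).
\end{equation}
Here $N$ is a multiple of $R$. The numbers $\alpha_j\ge0$ and the weights $b_j$ on $\Z^{k-1}$ depend on $n$, are constant in $j$ on each \emph{group} $\{mR,\dots,(m+1)R-1\}$, and satisfy
\[
\|b_j\|=1,\qquad\max_j\partial b_j\to0,\qquad\max_j\alpha_j\to0,\qquad\sum_j\alpha_j^2\to1 .
\]
(When $\alpha_j=0$, take for $b_j$ any weight that occurs with a non-zero coefficient.) Choosing one $b_j$ for each $n$, in any way, produces a flat sequence. Hence the conclusions of Step~1 and the bound defining $\tau_w(g)$ hold uniformly in $j$.

\smallskip
\emph{Step 3: mirror images of the blocks.} For $r\ge g$ let
\[
\rho_j(r)=\tn{S_{b_j}(w)}_r^2+\tn{S_{b_j}(w)}_{-r}^2 .
\]
By Lemma~\ref{lem:transfer}(ii), $\rho_j$ is non-increasing. Thus $\sum_{s\ge1}\rho_j(2gs)\le g^{-1}\sum_{r\ge g}\rho_j(r)$, and
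\begin{equation}\label{eq:eta}
\sum_j\ell\alpha_j^2\sum_{s\ge1}\rho_j(2gs)\le\eta+o(1).
\end{equation}
The variable $D_j$ is $\alpha_jL^{-1/2}$ times a sum of $\ell$ translates of $S_{b_j}(w)$, centred at heights in $I_j=[2jL,2jL+2\ell]$. By the triangle inequality,
\begin{equation}\label{eq:mirrorD}
\tn{D_j}_m^2\le\ell\alpha_j^2\rho_j(r)\qquad\text{whenever }\operatorname{dist}(m,I_j)\ge r\ge g .
\end{equation}
For $j\ne j'$, the height $m=(j+j')L+\ell$ lies between $I_j$ and $I_{j'}$, at distance at least $2g|j-j'|$ from both. By~\eqref{eq:CS}, $2|\E[D_jD_{j'}]|\le\tn{D_j}_m^2+\tn{D_{j'}}_m^2$. So~\eqref{eq:eta} and~\eqref{eq:mirrorD} give $\sum_{j\ne j'}|\E[D_jD_{j'}]|\le2\eta+o(1)$. Together with~\eqref{eq:LLN}, this yields
\begin{equation}\label{eq:variance}
\bigg|\E\Big[\Big(\sum_jD_j\Big)^2\Big]-\E[V]\bigg|\le2\eta+\epsilon_R+o(1).
\end{equation}

\smallskip
\emph{Step 4: the characteristic function.} Fix $t\in\R$ and a real $\cJ_k$-measurable $Z$ with $|Z|\le1$. Following Lindeberg's method, set
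\[
\Psi_j=\exp\Big(\ii t\sum_{j'<j}D_{j'}\Big),\qquad Z_j=Z\exp\Big(-\frac{t^2}2V\sum_{j'\ge j}\alpha_{j'}^2\Big).
\]
Then
\begin{equation}\label{eq:telescope}
\begin{split}
Z_N\Psi_N-Z_0\Psi_0&=\sum_jZ_{j+1}\Psi_j\big(e^{\ii tD_j}-e^{-t^2\alpha_j^2V/2}\big)\\
&=\sum_jZ_{j+1}\Psi_j\Big(\ii tD_j-\frac{t^2}2\big(D_j^2-\alpha_j^2V\big)+\zeta_j\Big),
\end{split}
\end{equation}
where $|\zeta_j|\le\min(t^2D_j^2,|tD_j|^3)+t^4K_w^2\alpha_j^4$. The variables $S_{b_j}(u_j)^2$ are uniformly integrable and $\max_j\alpha_j\to0$, so $\sum_j\E|\zeta_j|=o(1)$.

For the linear terms we apply Proposition~\ref{prop:key} with
\[
q_j=2jL-3g,\qquad h=2g,\qquad F_j=e^{\ii tD_j},\qquad G_j=Z_{j+1}D_j .
\]
The interval $[q_j+h,q_{j+1}]$ is the $g$-neighbourhood of $I_j$, so $F_j$ has the required form. By Lemma~\ref{lem:invariant} and~\eqref{eq:mirrorD}, we have $G_j\in L_{q_j}^+$ and $\tn{G_j}_{q_j-sh}^2\le\ell\alpha_j^2\rho_j(2g(s+1))$. Therefore~\eqref{eq:eta} gives
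\[
\sum_j\big|\E[Z_{j+1}\Psi_jD_j]\big|\le\sqrt\eta+o(1).
\]

In the quadratic terms, replace the factor $Z_{j+1}\Psi_j$ by its value at the first index of the group of $j$. The difference is bounded by $2$, and its $L^1$ norm is $O(R\max_j\alpha_j)$. By uniform integrability the total error is $o(1)$. After the replacement, \eqref{eq:LLN} and the $U$-invariance of $V$ show that the group of $j$ contributes at most $\frac{t^2}2R\alpha_j^2(\epsilon_R+o(1))$ in expectation. The quadratic terms thus contribute at most $t^2\epsilon_R/2+o(1)$.

We insert these bounds in~\eqref{eq:telescope}, use~\eqref{eq:blocks} and~\eqref{eq:variance}, and let first $n\to\infty$ and then $R\to\infty$. With $\delta=\sqrt{2K_wg/L}+\sqrt{2\eta}$, we get
\begin{equation}\label{eq:approx}
\begin{split}
\limsup_{n\to\infty}\big|\E\big[Ze^{\ii tS_{a^n}(w)}\big]-\E\big[Ze^{-t^2V/2}\big]\big|&\le|t|\,\delta,\\
\limsup_{n\to\infty}\big|\|S_{a^n}(w)\|_2-\E[V]^{1/2}\big|&\le\delta .
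\end{split}
\end{equation}

\smallskip
\emph{Step 5: conclusion.} By (M), we can choose $\ell=\ell(g)$ so that $\ell/g\to\infty$ and $\eta\to0$ as $g\to\infty$. Let $V_g$ and $\delta_g$ be the corresponding values of $V$ and $\delta$. They do not depend on $\{a^n\}$, $t$ or $Z$, and $\delta_g\to0$. Applying~\eqref{eq:approx} for $g$ and for $g'$, with $t=1$ and $Z=\operatorname{sign}(V_{g'}-V_g)$, we find
\[
\big\|e^{-V_g/2}-e^{-V_{g'}/2}\big\|_1\le\delta_g+\delta_{g'} .
\]
As $0\le V_g\le K_w$, the sequence $V_g$ converges in $L^1$ to a bounded $\cJ_k$-measurable function $\Sigma_k(w)$. Letting $g\to\infty$ in~\eqref{eq:approx} proves~\eqref{eq:Pk}.
\end{proof}

We record the form in which we use the proposition for sums over all of $\Z^d$.

\begin{cor}\label{cor:flat}
Let $\mu$ be ergodic, and let $\{X_i\}_{i\in\Z^d}$ be real local functions with $X_{i+2y}=U^yX_i$. Suppose that
\begin{equation}\label{eq:BX}
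\E\Big[\Big(\sum_ia_iX_i\Big)^2\ \Big|\ \cI_1\Big]\le K\|a\|^2
\end{equation}
for every weight $a$ on $\Z^d$, and that $v=\sum_{i\in\{-1,0\}^d}X_i$ satisfies \textup{(M)}. Then there is $\sigma^2\in[0,K]$ such that $\sum_ia_i^nX_i\longrightarrow_d\mathcal N(0,\sigma^2)$, with convergence of second moments, for every flat sequence $\{a^n\}$.
\end{cor}

\begin{proof}
Condition (B) follows from~\eqref{eq:BX}, and $\Sigma_d(v)$ is constant by ergodicity. Let $c^n_y=a^n_{2y}$. The weight that equals $c^n_y$ on each block $2y+\{-1,0\}^d$ differs from $a^n$ by $O(\partial a^n)$ in norm. Hence $\|c^n\|^2\to2^{-d}$, and by~\eqref{eq:BX} we have $\sum_ia_i^nX_i-S_{c^n}(v)\to0$ in $L^2$. As $\partial c^n\le2\,\partial a^n$, the sequence $c^n/\|c^n\|$ is flat. Proposition~\ref{prop:general} gives the result with $\sigma^2=2^{-d}\Sigma_d(v)$, and $\sigma^2\le K$ by~\eqref{eq:BX}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CLT}]
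Let $X_i=f\circ T^i$. Since $\cI_1$ is trivial, \eqref{eq:BX} holds with $K=\sum_i|\E[f(f\circ T^i)]|$. To check (M), let $w\in\cE_k$ and let $b$ be a weight on $\Z^{k-1}$ with $\|b\|=1$. Using $\theta_{k,m}=U_k^m\theta_{k,0}$,
\[
\tn{S_b(w)}_{k,m}^2=\sum_{y,y'}b_yb_{y'}\E\big[w\cdot U^{y'-y+me_k}\theta_{k,0}w\big]\le\sum_{y\in\Z^{k-1}}\big|\E\big[w\cdot U^{y+me_k}\theta_{k,0}w\big]\big| .
\]
The last expression does not depend on $b$. It is summable over $m$ by~\eqref{eq:summable}, because $w$ is a finite linear combination of translates of $f$. So (M) holds.

We apply Corollary~\ref{cor:flat} to the flat sequence $a^n=|\Gamma_n|^{-1/2}\1_{\Gamma_n}$. By dominated convergence and the F\o lner property, the second moments tend to $\sum_i\E[f(f\circ T^i)]$.
\end{proof}

\subsection{Bounds for Covariances}\label{subsec:cov}

For a symmetric observable the covariances between parallel layers are non-negative. This makes condition (M) automatic.

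\begin{lem}\label{lem:symmetric}
Let $v\in L^2(\mu)$ be a real function of the spins in $[-1,1]^d$, with $\theta_{j,0}v=v$ for all $j$. For $1\le k\le d$ and $w\in\cE_k$, set
\[
s_n(w)=n^{-k}\Big\|\sum_{y\in\{0,\dots,n-1\}^k}U^yw\Big\|_2^2,\qquad s_\infty(w)=\liminf_{n\to\infty}s_n(w).
\]
If $s_\infty(w)<\infty$, then:
\begin{enumerate}[(i)]
\item $\|S_a(w)\|_2^2\le s_\infty(w)\|a\|^2$ for every weight $a$ on $\Z^k$. In particular, $s_n(w)\to s_\infty(w)$.
\item $\tau_w(g)\le2^k\big(s_\infty(w)-s_g(w)\big)$ for all $g\ge1$.
\end{enumerate}
Consequently, if $s_\infty(v)<\infty$ for $k=d$, then $v$ satisfies \textup{(M)}.
\end{lem}

\begin{proof}
Fix a direction $j\le k$. For weights $b,b'$ supported on $\{y\in\Z^k:y_j=0\}$ and $r\in\Z$, let
\[
B_r(b,b')=\E\big[S_b(w)\cdot U_j^rS_{b'}(w)\big].
\]
The function $S_{b'}(w)$ is fixed by $\theta_{j,0}$ and depends only on the spins in $\{|z_j|\le1\}$. Hence $U_j^rS_{b'}(w)=\theta_{j,r}S_{b'}(w)$. So $B_r=B_{-r}$ is a symmetric positive semi-definite form, by reflection positivity if $r\ne0$ and trivially if $r=0$. Write $B_r(b)=B_r(b,b)$, and let $b^{(n)}$ be the weight formed by $n$ consecutive copies of $b$ in direction $j$. Then
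\begin{equation}\label{eq:Fejer}
n^{-1}\|S_{b^{(n)}}(w)\|_2^2=\sum_{|r|<n}\Big(1-\frac{|r|}n\Big)B_r(b).
\end{equation}

(i) Let the support of $a$ have diameter at most $m$ in direction $j$, and let $a_s$ be its slices in that direction. For $n>m$,
\[
\|S_a(w)\|_2^2=\sum_{s,s'}B_{s'-s}(a_s,a_{s'})\le\sum_s\sum_{|r|\le m}B_r(a_s)\le\Big(1-\frac mn\Big)^{-1}\sum_sn^{-1}\big\|S_{a_s^{(n)}}(w)\big\|_2^2 .
\]
Take $m$ to be the diameter of the support of $a$, and apply this for $j=1,\dots,k$ in turn. We get $\|S_a(w)\|_2^2\le(1-m/n)^{-k}s_n(w)\|a\|^2$. Letting $n\to\infty$ proves (i).

(ii) By (i), the \emph{defect}
\[
\Delta(a)=s_\infty(w)\|a\|^2-\|S_a(w)\|_2^2
\]
is a bounded non-negative quadratic form. Also, (i) and~\eqref{eq:Fejer} give
\begin{equation}\label{eq:sumB}
\sum_{r\in\Z}B_r(b)\le s_\infty(w)\|b\|^2 .
\end{equation}
Suppose that the slices of $a$ in direction $j$ are equal to $b_m$ on each interval $[mg,(m+1)g)$, and let $a_{[m]}$ be the restriction of $a$ to the corresponding slab. Bounding each $|B_{s'-s}(a_s,a_{s'})|$ by the mean of $B_{s'-s}(a_s)$ and $B_{s'-s}(a_{s'})$, and using~\eqref{eq:Fejer} and~\eqref{eq:sumB}, we find
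\[
\sum_{m\ne m'}\big|\E\big[S_{a_{[m]}}(w)S_{a_{[m']}}(w)\big]\big|\le\sum_m\Big(g\sum_{r\in\Z}B_r(b_m)-\|S_{a_{[m]}}(w)\|_2^2\Big)\le\sum_m\Delta(a_{[m]}).
\]
Therefore $\Delta(a)\le2\sum_m\Delta(a_{[m]})$. If $a$ is constant on each cube $gy+[0,g)^k$, we can apply this in all $k$ directions, and we obtain
\begin{equation}\label{eq:defect}
\Delta(a)\le2^k\big(s_\infty(w)-s_g(w)\big)\|a\|^2 .
\end{equation}

Now take $j=k$, and let $\{b^n\}$ be flat on $\Z^{k-1}$. Put $a^n=g^{-1/2}(b^n)^{(g)}$, so that $\|a^n\|=1$. By~\eqref{eq:Fejer} and~\eqref{eq:sumB},
\[
\sum_{|m|\ge g}\tn{S_{b^n}(w)}_{k,m}^2=\sum_{|m|\ge g}B_m(b^n)\le\Delta(a^n).
\]
By flatness, $a^n$ is within $o(1)$ of a weight that is constant on the cubes $gy+[0,g)^k$. So (ii) follows from~\eqref{eq:defect}.

Finally, if $s_\infty(v)<\infty$, then (i) for $v$ shows that $s_\infty(w)<\infty$ for all $k$ and $w\in\cE_k$. Then (i) and (ii) for $w$ give (M).
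\end{proof}

If $f$ is a cube function, then $v=\sum_{i\in\{-1,0\}^d}f_i$ has the form required in Lemma~\ref{lem:symmetric}, since each $\theta_{j,0}$ permutes the summands.

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
With $v$ as above, $\sum_{i\in\Gamma_n}f_i=\sum_{y\in\{1,\dots,n\}^d}U^yv$. Hence the normalised variance equals $2^{-d}s_n(v)$. If $s_\infty(v)=\infty$, it tends to infinity. Otherwise Lemma~\ref{lem:symmetric} shows that it converges and that (M) holds. The same lemma gives (B), as $\cI_1$ is trivial. The CLT follows from Proposition~\ref{prop:general} with $k=d$.
\end{proof}

\subsection{From the Pressure to the Brownian Sheet}\label{subsec:pressure}

The product measure $\lambda$ on the torus $\Lat/2N\Z^d$ is reflection positive for reflections through planes of sites. It therefore satisfies the chessboard estimate~\cite{FILS78}, see also~\cite[Chapter~10]{FV17}: if a bounded non-negative cube function $F^{(i)}$ is given for each unit cube of the torus, then
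\begin{equation}\label{eq:chess}
\int\prod_iF^{(i)}_i\,d\lambda\le\prod_i\Big(\int\prod_jF^{(i)}_j\,d\lambda\Big)^{1/(2N)^d}.
\end{equation}
We also use the Gibbs inequality: if $\Phi\ge0$ is a bounded function of the spins in a bounded set $E$, then
\begin{equation}\label{eq:Gibbs}
\E_\mu[\log\Phi]-H_E(\mu)\le\log\int\Phi\,d\lambda .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:phases}]
Let $p$ be the lower limit in~\eqref{eq:pressure}. In~\eqref{eq:chess}, take $F^{(i)}=\omega$ on a finite set $\Gamma$ and $F^{(i)}=1$ elsewhere. Letting $N\to\infty$ gives
\begin{equation}\label{eq:free0}
\int\prod_{i\in\Gamma}\omega_i\,d\lambda\le e^{p|\Gamma|}.
\end{equation}
In particular $\log\int\omega\,d\lambda\le p\le\log\|\omega\|_\infty$. Taking $\Gamma=\{0,\dots,2N-2\}^d$, and bounding the other factors on the torus by $\|\omega\|_\infty$, we get $\log\cZ_N(\omega)\le(2N)^dp+O(N^{d-1})$. So the limit exists.

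Let $\mu$ be a limit point of $\{\mu_N\}$. Under $\mu_N$, given the spins on the hyperplanes $z_k=m$ and $z_k=m+N$, the two halves of the torus are independent and their laws are mirror images. Hence $\E_{\mu_N}[F\cdot\theta_{k,m}F]\ge0$ for every real local $F$ on $\{z_k\ge m\}$ and all large $N$. Passing to the limit for continuous $F$, and using density, we see that $\mu$ is reflection positive. If $B\in\cJ_d$, then Lemma~\ref{lem:invariant} gives
\[
\E_\mu[\1_B\,\theta_{k,m}G]=\E_\mu[\1_BG]\qquad\text{and}\qquad\E_\mu[\1_BF\cdot\theta_{k,m}F]=\tn{\1_BF}_{k,m}^2\ge0
\]
for bounded $G$ and for $F$ as above. Letting $F$ and $G$ range over countable dense families of continuous functions, we conclude that almost every ergodic component of $\mu$ is reflection positive.

Relative entropy with respect to a product measure is superadditive. So for even $M$,
\[
(2N)^{-d}\log\cZ_N(\omega)\le\E_{\mu_N}[\log\omega]-(2N)^{-d}\lfloor2N/M\rfloor^dH_{[0,M)^d}(\mu_N).
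\]
Relative entropy is lower semicontinuous, and $\log\omega$ is continuous on the closed set $\{\omega>0\}$ that carries these measures. Letting $N\to\infty$ and then $M\to\infty$ gives $p\le\E_\mu[\log\omega]+s(\mu)$. By~\eqref{eq:Gibbs} and~\eqref{eq:free0}, the reverse inequality holds for every reflection invariant measure. Specific entropy is the average of the specific entropies of the ergodic components~\cite[Chapter~15]{Geo11}, so almost every component attains equality.
\end{proof}

The pressure describes exponential moments only up to a surface term, which is far larger than the scale of the CLT. The next lemma removes this term from the upper bound. The idea of using many copies of an observable to make the boundary negligible is from~\cite{HP22}.

\begin{lem}\label{lem:chess}
Let $\mu$ be a phase of $\omega$ and let $f$ be a continuous cube function. For every weight $a$ on $\Z^d$, almost surely
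\[
\E_\mu\Big[\exp\Big(\sum_ia_if_i\Big)\ \Big|\ \cI_1\Big]\le\exp\Big(\sum_i\big(p_f(a_i)-p_f(0)\big)\Big).
\]
\end{lem}

\begin{proof}
Let $F=\exp(\sum_ia_if_i)$, and let $b$ denote the right-hand side. As in~\eqref{eq:free0}, the chessboard estimate gives, for finite $\Gamma$ and real $t_i$,
\begin{equation}\label{eq:free}
\int\prod_{i\in\Gamma}\omega_ie^{t_if_i}\,d\lambda\le\exp\Big(\sum_{i\in\Gamma}p_f(t_i)\Big).
\end{equation}

We first show that $\E_\mu[F]\le b$. After a shift by $2\Z^d$, we may assume that $a$ is supported in $\{0,\dots,2L-1\}^d$. For $\delta>0$ and $N=2LM$, let
\[
\Phi=\prod_{i\in\{0,\dots,N-1\}^d}\omega_i\prod_{y\in\{0,\dots,M-1\}^d}\big(1+\delta\,U^{Ly}F\big).
\]
Expanding the second product and applying~\eqref{eq:free} to each term, we get
\[
\int\Phi\,d\lambda\le e^{N^dp(\omega)}(1+\delta b)^{M^d}.
\]
On the other hand, $\mu$ is an equilibrium measure, so as $M\to\infty$,
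\[
\E_\mu[\log\Phi]-H_{[0,N]^d}(\mu)=N^dp(\omega)+M^d\,\E_\mu[\log(1+\delta F)]+o(M^d).
\]
Hence~\eqref{eq:Gibbs} yields $\E_\mu[\log(1+\delta F)]\le\log(1+\delta b)$. Dividing by $\delta$ and letting $\delta\to0$ gives $\E_\mu[F]\le b$.

This bound holds for every weight. Applied to a sum of disjoint translates of $a$, it gives $\E_\mu\big[\prod_{j\in J}U_1^{jL}F\big]\le b^{|J|}$ for finite $J\subset\Z$. Since $F$ is bounded, for fixed $m\ge1$ we get
\[
\E_\mu\bigg[\Big(\frac1R\sum_{j=0}^{R-1}U_1^{jL}F\Big)^m\bigg]\le b^m+O(1/R).
\]
By the ergodic theorem and Lemma~\ref{lem:invariant}, the averages converge to $\E_\mu[F\mid\cI_1]$. So this function has $L^m$ norm at most $b$ for every $m$, and it is at most $b$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FCLT}]
Let $X_i=f_i-p_f'(0)$ and $\varphi(t)=p_f(t)-p_f(0)-tp_f'(0)$. The function $\varphi$ is non-negative and Lipschitz, and $\limsup_{t\to0}t^{-2}(\varphi(t)+\varphi(-t))=\chi(f)$. Hence there is $C$ with $\varphi(t)\le Ct^2$ for all real $t$. For a weight $a$, write $X(a)=\sum_ia_iX_i$. By Lemma~\ref{lem:chess},
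\begin{equation}\label{eq:subgauss}
\E_\mu\big[e^{tX(a)}\mid\cI_1\big]\le\exp\Big(\sum_i\varphi(ta_i)\Big)\le e^{Ct^2\|a\|^2}.
\end{equation}
Averaging the first inequality over $\pm t$, and using $\cosh u\ge1+u^2/2$, we obtain as $t\to0$
\[
t^2\,\E_\mu[X(a)^2\mid\cI_1]\le\sum_i\big(\varphi(ta_i)+\varphi(-ta_i)\big)+O(t^4).
\]
Thus~\eqref{eq:BX} holds with $K=\chi(f)$. Also, \eqref{eq:subgauss} and Jensen's inequality give $t\,\E_\mu[X_0]\le Ct^2$ for all $t$, so $\E_\mu[f]=p_f'(0)$.

By~\eqref{eq:BX}, the function $v=\sum_{i\in\{-1,0\}^d}X_i$ has $s_\infty(v)<\infty$. It satisfies (M) by Lemma~\ref{lem:symmetric}. Corollary~\ref{cor:flat} now gives $\sigma^2\in[0,\chi(f)]$ such that
\begin{equation}\label{eq:flatCLT}
X(a^n)\longrightarrow_d\mathcal N(0,\sigma^2)\qquad\text{for every flat sequence }\{a^n\}.
\end{equation}
All moments converge by~\eqref{eq:subgauss}. This proves the CLT along F\o lner sequences.

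Next, let $h=\sum_jc_j\1_{[0,t^{(j)}]}$ be a finite linear combination, with $t^{(j)}\in[0,1]^d$. Then
\[
n^{-d/2}\sum_jc_jW_{n,t^{(j)}}(f)=X(a^n),\qquad a_i^n=n^{-d/2}\int_{Q_i}h(z/n)\,dz .
\]
Here $\|a^n\|^2\to\int h^2$ and $\partial a^n=O(n^{-1/2})$. So~\eqref{eq:flatCLT} shows that $X(a^n)\longrightarrow_d\mathcal N(0,\sigma^2\int h^2)$. By the Cram\'er--Wold device, the finite-dimensional distributions of $n^{-d/2}W_n(f)$ converge to those of $\sigma W$.

Finally, $n^{-d/2}(W_{n,t}(f)-W_{n,s}(f))=X(a)$ for a weight with
\[
\|a\|^2\le\Leb([0,t]\triangle[0,s])\le\|t-s\|_1 .
\]
By~\eqref{eq:subgauss}, its $q$-th absolute moment is at most $C_q\|t-s\|_1^{q/2}$ for every $q$, uniformly in $n$. Kolmogorov's criterion with $q>2d$ gives tightness in $\mathcal C([0,1]^d)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
Condition on all spins outside the $n^d$ open boxes $My+(0,M)^d$, where $y\in\{0,\dots,n-1\}^d$. Each unit cube meets at most one of these boxes, and $\mu$ is a Gibbs measure. So the configurations in the boxes are conditionally independent, and the law of each depends only on the spins on its boundary. The variance of $\sum_{i\in\{0,\dots,nM-1\}^d}f_i$ is at least its expected conditional variance, which is $n^d$ times the expectation in the statement. Dividing by $(nM)^d$ and letting $n\to\infty$ proves the inequality.

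If $\omega>0$, then $\mu$ and its conditional laws in a box have full support. Suppose that a change of one spin changes $\sum_if_i$ in some configuration. After a shift by $2\Z^d$, that spin lies in $(0,4)^d$. By continuity of $f$, the conditional variance for $M=4$ is then positive on a non-empty open set of boundary conditions.
\end{proof}

\end{document}
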